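\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\title{Critical zeros of Dirichlet $L$-functions and the minor arcs}
\author{Claude}
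\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $\chi$ be a primitive character of conductor $q>1$. We write the non-trivial zeros of $L(s,\chi)$ as
\[
\rho=\tfrac12+i\gamma,\qquad |\Im\gamma|<\tfrac12,
\]
so a zero lies on the critical line exactly when $\gamma$ is real. By the functional equation, $\gamma$ and $\bar\gamma$ occur with the same multiplicity. Let $N(T,\chi)$ count the zeros with $|\Re\gamma|\le T$ with multiplicity. Let $N_d(T,\chi)$ count the distinct ones, and $N_{00}(T,\chi)$ those which are simple and critical. The three numbers are expected to be equal.

Conrey and Iwaniec \cite{CI} proved that almost all zeros of $\zeta(s)L(s,\chi)$ are simple and critical in certain ranges of height, provided $\chi$ is an exceptional real character, meaning that $L(1,\chi)\log q$ tends to zero. Such characters have now been shown not to exist \cite{O2}. It remains to ask how close to 100\% one can come for actual $L$-functions. For a fixed character the proportion 67.25\% is obtained in \cite{AF}, and later refinements for $\zeta(s)$ are surveyed in \cite{K}.

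We consider the family $\Fc=\Fc(Q)$ of all primitive characters with $1<q\le Q$. It has about $18\pi^{-4}Q^2$ members, and $\E$ denotes the unweighted mean over $\Fc$. With various smooth weights, the following proportions of simple critical zeros are known for this family. Conrey, Iwaniec and Soundararajan \cite{CIS1} obtained 56\% by Levinson's method, and Sono \cite{S2} raised this to 60.44\%. The best unconditional value we know of is 81.1\%, stated in a remark of \cite{AF}. Under the Generalized Riemann Hypothesis (GRH), Chandee, Lee, Liu and Radziwi\l\l\ \cite{CLLR} obtained $11/12$. This was improved to 93.22\% in \cite{S1} and to 93.50\% in \cite{CGL}, with a further small gain in \cite{X}.

We shall prove 93.2\% with no hypothesis.

The conditional results rest on the mean square of sums over primes $p\le Q^{2-\eps}$ twisted by $\chi\in\Fc$. Evaluating it requires control of the primes twisted by characters of smaller conductor, and this is where GRH enters. We show that these characters contribute with a definite sign. For arbitrary coefficients on the primes, the mean square over $\Fc$ is asymptotic to the diagonal \emph{minus} the integral of the associated exponential sum over the major arcs. To count critical zeros one needs only an upper bound for the mean square. A lower bound for the major arcs therefore suffices, and the trivial character supplies one of the conjectured size.

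We put $e(x)=e^{2\pi ix}$ and let $\|x\|$ be the distance from a real number $x$ to $\Z$. For sequences and functions $\|\cdot\|$ is the $\ell^2$ or $L^2$ norm, and for operators it is the Hilbert--Schmidt norm. A star restricts a sum to primitive characters or to reduced residue classes. The symbol $o(1)$ refers to $Q\to\infty$. Implied constants may depend on any quantity declared to be fixed.

\section{Statement of Results}

Throughout, the height $T=T(Q)$ satisfies
\begin{equation}\label{eq:T}
T\gg1,\qquad \frac{\log T}{\log Q}\to\theta
\end{equation}
for some fixed $\theta\ge0$. In particular $T$ may be any positive constant.

\begin{theorem}\label{thm:main}
If $\theta=0$, then for all sufficiently large $Q$ we have
\begin{align*}
\sum_{1<q\le Q}\ \sumstar_{\chi\bmod q}N_{00}(T,\chi)&>0.932\sum_{1<q\le Q}\ \sumstar_{\chi\bmod q}N(T,\chi),\\
\sum_{1<q\le Q}\ \sumstar_{\chi\bmod q}N_{d}(T,\chi)&>0.966\sum_{1<q\le Q}\ \sumstar_{\chi\bmod q}N(T,\chi).
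\end{align*}
\end{theorem}

This is a case of a result which covers all polynomial heights. Put
\begin{equation}\label{eq:lambda}
L=\log QT,\qquad \Nc=\frac{TL}{\pi},\qquad \lambda=\frac{2+\theta}{1+\theta}.
\end{equation}
For a bounded function $v\ge0$ with $\int v=1$ put
\begin{equation}\label{eq:kappa}
\kappa(v)=1-\int v(x)^2dx+\iint(1-|x-y|)^+v(x)v(y)\,dx\,dy.
\end{equation}

\begin{theorem}\label{thm:general}
Assume \eqref{eq:T}, and let $v$ be fixed and supported in $[-\lambda/2,\lambda/2]$. Then $\E N(T,\chi)\le(1+o(1))\Nc$, while
\[
\E N_{00}(T,\chi)\ge(\kappa(v)-o(1))\Nc,\qquad
\E N_d(T,\chi)\ge\tfrac12(1+\kappa(v)-o(1))\Nc.
\]
\end{theorem}

A constant $v$ gives $\kappa(v)=1-1/(3\lambda^2)$. For example, at height $T=Q$ at least $23/27-o(1)$ of the zeros are simple and critical.

The new ingredient is an asymptotic form of the large sieve. Given $H\ge1$ and $Y>0$, let $\Mf(Y)$ be the set of $\alpha\in\R/\Z$ such that
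\begin{equation}\label{eq:arcs}
\|r\alpha\|\le Y/Q\quad\text{for some integer }1\le r\le YH/Q.
\end{equation}
We call $\Mf=\Mf(1)$ the major arcs and its complement $\mf$ the minor arcs.

\begin{theorem}\label{thm:sieve}
Fix $\eps>0$ and let $1\le H\le Q^{2-\eps}$. Let $(a_n)$ be complex numbers supported on an interval of length $H$, and on integers with no prime factor $p\le Q$. Put $S(\alpha)=\sum a_ne(n\alpha)$. Then
\begin{equation}\label{eq:sieve}
\E\Big|\sum_na_n\chi(n)\Big|^2=\int_{\mf}|S(\alpha)|^2d\alpha+o(\|a\|^2),
\end{equation}
uniformly in $H$, the interval and the coefficients.
\end{theorem}

\begin{remarks*}
In particular the left side of \eqref{eq:sieve} is at most $(1+o(1))\|a\|^2$. The classical large sieve inequality gives the constant $\pi^4/18=5.41\dots$ in place of $1$.

The asymptotic large sieve originates in \cite{CIS2}. The fine structure of the large sieve over Farey fractions was studied by Ramar\'e \cite{R} and by Boca and Radziwi\l\l\ \cite{BR}. Harper and Soundararajan \cite{HS} bound the variance of a sequence in progressions from below by an integral over minor arcs. Here the opposite inequality is the one that matters. Our proof is a lattice point count combined with a device of Bombieri and Davenport \cite{BD}.
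\end{remarks*}

The three theorems above make no use of the recent work on zero-free regions. With it, our upper bound for the pair correlation becomes an asymptotic formula in a range going well beyond Montgomery's $|\alpha|<1$. We use the theorem of \cite{O1} that
\begin{equation}\label{eq:quasi}
\text{no Dirichlet $L$-function, $\zeta(s)$ included, vanishes in $\Re s>7/8$.}
\end{equation}
Any constant below $1$ would serve in place of $7/8$.

\begin{theorem}\label{thm:pair}
Fix a real even function $g\in C_c^\infty(\R)$ and a continuous even function $w$ with compact support in $(-\frac{12}7,\frac{12}7)$. Put $\Phi(z)=\int g(u)e^{izu}du$ and $\widehat w(z)=\int w(\alpha)e^{i\alpha z}d\alpha$. Then
\begin{multline*}
\E\sum_{\gamma}\sum_{\gamma'}\Phi(\gamma)\Phi(\gamma')\,\widehat w\big((\gamma-\gamma')\log Q\big)\\
=\Big(w(0)+\int w(\alpha)\min(|\alpha|,1)\,d\alpha+o(1)\Big)\|g\|^2\log Q,
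\end{multline*}
where $\gamma,\gamma'$ run over the zeros of $L(s,\chi)$ with multiplicity.
\end{theorem}

\begin{remarks*}
Under GRH a formula of this kind holds on $(-2,2)$ by \cite{CLLR}. Exceptional characters would force the spacing of zeros known as the Alternative Hypothesis, whose form factor is $2-|\alpha|$ for $1<|\alpha|<2$; see \cite{BGST2}. Theorem \ref{thm:pair} shows that the family $\Fc$ does not have this form factor.

Our results are averages and say nothing new about an individual $L$-function. Theorem \ref{thm:main} also stays about 0.3\% below what is known under GRH. The paper \cite{X} mentions an announced proof of the Riemann Hypothesis, which we have not seen and do not use.
\end{remarks*}

\section{The Inertia Method}\label{sec:inertia}

Levinson's method, which is used in \cite{CI} and \cite{CIS1}, detects critical zeros through a mollified mean value. Montgomery's method \cite{M2} detects simple zeros through pair correlation and originally required the Riemann Hypothesis. His formula was freed from that hypothesis in \cite{BGST1}. The count of zeros was freed from it in \cite{AF}, by an argument credited there to the AI system Claude, which uses the signature of Weil's Hermitian form. Lamzouri \cite{La} recast the argument in Hilbert space, and Hua and Yang \cite{HY} applied it to the characters of one prime modulus. This section adapts the method to smooth weights. The next lemma is a form of the rank--trace inequality of \cite{AF}.

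\begin{lemma}\label{lem:rank}
Let $G_1,G_2$ be Hermitian operators of finite rank. Suppose $G_1\ge0$ has rank and trace at most $s$, and $G_2$ has at most $b$ positive eigenvalues. Then
\[
4\tr(G_1+G_2)-\|G_1+G_2\|^2\le3s+4b.
\]
\end{lemma}

\begin{proof}
Write $G_2=G_+-G_-$ with $G_\pm\ge0$ and $G_+G_-=0$, and put $G_0=G_1-G_-$. Since $\tr G_0G_+=\tr G_1G_+\ge0$, we have $\|G_1+G_2\|^2\ge\|G_0\|^2+\|G_+\|^2$. It therefore suffices to bound the sum of $4x-x^2$ over the eigenvalues $x$ of $G_+$ and of $G_0$. Those of $G_+$ contribute at most $4b$. Since $G_0\le G_1$, there are at most $s$ positive eigenvalues of $G_0$, and their sum is at most $s$. Each contributes at most $2x+1$, and the other eigenvalues contribute at most $0$.
\end{proof}

Fix $v$ as in \eqref{eq:kappa} with compact support in $(-\lambda/2,\lambda/2)$, and put
\begin{equation}\label{eq:w}
w(\alpha)=\int v(x)v(x+\alpha)\,dx.
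\end{equation}
Let $\Phi$ be an entire function with $0\le\Phi\le1$ on $\R$. Suppose that for the character at hand
\begin{equation}\label{eq:tail}
\sum_{|\Re\gamma|>T}|\Phi(\gamma)|e^{2L|\Im\gamma|}\ll1.
\end{equation}
We define
\begin{equation}\label{eq:ZI}
Z(u)=\sum_\gamma\Phi(\gamma)e^{i\gamma u},\qquad I=\frac1L\int w\Big(\frac uL\Big)|Z(u)|^2du.
\end{equation}

In $L^2(\R)$ consider the vectors $e_z(u)=L^{-1/2}v(u/L)^{1/2}e^{izu}$. They satisfy $\langle e_z,e_{\bar z}\rangle=1$ and $\|e_z\|\le e^{L|\Im z|}$. Let $x\otimes y$ denote the operator $h\mapsto\langle h,y\rangle x$, and put
\[
G=\sum_\gamma\Phi(\gamma)\,e_\gamma\otimes e_{\bar\gamma}.
\]
This operator is Hermitian and has kernel $L^{-1}\sqrt{v(u/L)v(u'/L)}\,Z(u-u')$. Hence $\tr G=Z(0)$ and $\|G\|^2=I$. By \eqref{eq:tail}, the terms with $|\Re\gamma|>T$ have total trace norm $O(1)$.

Among the remaining terms, let $G_1$ collect the $s=N_{00}(T,\chi)$ simple real $\gamma$, and let $G_2$ collect the others. Then $G_1\ge0$ has rank and trace at most $s$. A multiple real $\gamma$ gives an operator of rank at most one. A non-real pair $\{\gamma,\bar\gamma\}$ gives an operator of the shape
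\[
x\otimes y+y\otimes x=\tfrac12(x+y)\otimes(x+y)-\tfrac12(x-y)\otimes(x-y).
\]
Thus $G_2$ has at most $b$ positive eigenvalues, where $b$ is the number of distinct multiple real $\gamma$ plus the number of distinct non-real pairs. We have $N(T,\chi)\ge s+2b$ and $N_d(T,\chi)\ge s+b$. Therefore Lemma \ref{lem:rank} gives

\begin{lemma}\label{lem:count}
If \eqref{eq:tail} holds, then both $N_{00}(T,\chi)+2N(T,\chi)$ and $2N_d(T,\chi)+N(T,\chi)$ are at least
\[
4Z(0)-I-O(1+I^{1/2}).
\]
\end{lemma}

\section{A Partition of $Z(u)$}\label{sec:partition}

Put $W=(T+2)\log Q$.

\begin{definition}
A function $\Phi(z)=\int g(u)e^{izu}du$, which may depend on $Q$, is \emph{admissible} if $g$ is real, even and supported in $[-\Omega,\Omega]$ with $1\le\Omega T\ll\log W$, and if for every fixed $j$ and all large $Q$ we have $\Phi(t)\ll(1+|t|/T)^{-j}$ on $\R$.
\end{definition}

For an admissible function we have
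\begin{equation}\label{eq:g}
\Omega\ll\log\log Q,\qquad g^{(j)}\ll T^{j+1},\qquad\|g\|^2\ll T.
\end{equation}
The explicit formula (cf.\ \cite[Theorem 5.12]{IK}) reads
\[
Z(u)=\frac1{2\pi}\int\Phi(t)e^{itu}\omega(t)\,dt-P(u)-\overline{P(-u)}.
\]
Here
\begin{equation}\label{eq:P}
P(u)=\sum_na_n(u)\chi(n),\qquad a_n(u)=\Lambda(n)n^{-1/2}g(\log n-u),
\end{equation}
and $\omega(t)=\log\frac q\pi+\Re\frac{\Gamma'}{\Gamma}\big(\frac{2-\chi(-1)}4+\frac{it}2\big)$. By Stirling's formula,
\[
\omega(t)=L+\log\frac qQ+\log\frac{2+|t|}T+O(1).
\]
Since $\E\log^2(Q/q)\ll1$, it follows, using Plancherel's theorem, that
\begin{equation}\label{eq:Z}
Z(u)=Lg(u)-P(u)-\overline{P(-u)}+E(u),
\end{equation}
where $\E|E(0)|\ll T$ and $\E\|E\|^2\ll T$.

The coefficients $a_n(u)$ vanish for $u<-\Omega$. In general they are supported on an interval of length $H=2e^u\sinh\Omega$. For $u=\alpha L$ we have
\begin{equation}\label{eq:H}
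Q(QT)^{\alpha-1}\le H\le Q^{1+o(1)}(QT)^{\alpha-1}.
\end{equation}
Thus $\alpha=1$ corresponds to $H=Q^{1+o(1)}$, and $\alpha=\lambda$ to $H=Q^{2+o(1)}$.

Put $D(u)=\sum_n|a_n(u)|^2$. By the classical large sieve \cite[Theorem 7.13]{IK},
\begin{equation}\label{eq:crude}
\E|P(u)|^2\ll D(u)\qquad\text{if }u\le(\lambda-\eps)L,
\end{equation}
for any fixed $\eps>0$. Mertens' estimates give $D(0)\ll T^2(1+\Omega)^2$ and $\int_{-\Omega}^\Omega D(u)\,du\ll T(1+\Omega)^2$. For any interval $J\subset[0,2L]$ they also give
\begin{equation}\label{eq:D}
\int_JD(u)\,du=\|g\|^2\int_Ju\,du+o(TL^2).
\end{equation}
So the part of $P(u)$ with $|u|\le\Omega$ is negligible in mean square. Once it is removed, the first three terms of \eqref{eq:Z} have disjoint supports. Applying Cauchy's inequality, \eqref{eq:crude} and \eqref{eq:D} to the cross terms with the negligible parts, we obtain

\begin{lemma}\label{lem:partition}
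Let $\Phi$ be admissible, and let $w$ be any fixed continuous even function with compact support in $(-\lambda,\lambda)$. Then
\begin{gather}
\E|Z(0)-Lg(0)|=o(TL),\label{eq:first}\\
\E I=w(0)L\|g\|^2+\frac2L\int_0^\infty w\Big(\frac uL\Big)\E|P(u)|^2du+o(TL).\label{eq:second}
\end{gather}
\end{lemma}

\section{The Diagonal Range}

Let $0\le u\le(1-\eps)L$, so that $H\le Q^{1-\eps/2}$. For $(mn,q)=1$ we have
\[
\sumstar_{\chi\bmod q}\chi(m)\overline\chi(n)=\sum_{k\mid(q,m-n)}\mu(q/k)\varphi(k).
\]
Given $m$ and $k$, at most $H/k$ integers $n\ne m$ in our interval satisfy $n\equiv m\pmod k$. Hence the terms $m\ne n$ contribute at most $\tau(q)HD(u)$ for each $q$. Their contribution to $\E|P(u)|^2$ is $o(D(u))$.

On the diagonal we lose the powers of primes $p\mid q$. The proportion of $\Fc$ with $p\mid q$ is $O(1/p)$, so after integration in $u$ the loss is $O(T)$. We bound the range $|u-L|\le\eps L$ by \eqref{eq:crude}, and use \eqref{eq:D}. This proves

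\begin{lemma}\label{lem:short}
For fixed $0\le\alpha_1<\alpha_2\le1-\eps$ we have
\[
\int_{\alpha_1L}^{\alpha_2L}\E|P(u)|^2du=L^2\|g\|^2\int_{\alpha_1}^{\alpha_2}\alpha\,d\alpha+o(TL^2).
\]
For small $\eps$, the integral over $|u-L|\le\eps L$ is at most $O(\eps TL^2)+o(TL^2)$, where the implied constant does not depend on $\eps$.
\end{lemma}

\section{Subtracting the Major Arcs}\label{sec:major}

We first record an identity of Bombieri and Davenport \cite{BD}. Let $(a_n)$ be a finite sequence supported on integers with no prime factor $p\le Q$. Put
\[
A_\beta(q)=\sumstar_{b\bmod q}\Big|S\Big(\frac bq+\beta\Big)\Big|^2,\qquad
B_\beta(q)=\sumstar_{\psi\bmod q}\Big|\sum_na_ne(n\beta)\psi(n)\Big|^2.
\]
For $q\le Q$ we expand $e(bn/q)$ in characters modulo $q$. If $q=rk$ and a character has conductor $r$, its Gauss sum has squared modulus $r\mu^2(k)$ when $(r,k)=1$, and vanishes otherwise. Hence
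\begin{equation}\label{eq:gauss}
A_\beta(q)=\sum_{\substack{rk=q\\(r,k)=1}}\frac r{\varphi(r)}\frac{\mu^2(k)}{\varphi(k)}B_\beta(r).
\end{equation}
We shall also use the standard inequality
\begin{equation}\label{eq:log}
\frac r{\varphi(r)}\sum_{\substack{k\le x\\(k,r)=1}}\frac{\mu^2(k)}{\varphi(k)}\ge\log x.
\end{equation}

Now let $(1+\eps)L\le u\le(\lambda-\eps)L$. The higher prime powers contribute $O(T)$ to $\int D(u)\,du$. By the large sieve and Cauchy's inequality, we may remove them from $P(u)$ at a cost of $o(TL^2)$ in the integrated mean square. The remaining coefficients are supported on primes $p>Q$, and $H\le Q^{2-\eps/2}$. Theorem \ref{thm:sieve}, whose proof we postpone to Sections \ref{sec:farey}--\ref{sec:proofsieve}, gives
\begin{equation}\label{eq:minus}
\int_J\E|P(u)|^2du=\int_J\Big(u\|g\|^2-\int_\Mf|S(\alpha)|^2d\alpha\Big)du+o(TL^2)
\end{equation}
for any interval $J$ in this range. Here
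\[
S(\alpha)=\sum_p(\log p)f(p)e(p\alpha),\qquad f(t)=t^{-1/2}g(\log t-u).
\]

The set $\Mf$ is the disjoint union of the arcs $|\alpha-b/r|\le1/(rQ)$ with $r\le H/Q$ and $(b,r)=1$. Put
\[
R=e^{u-L}Q^{-\eps/2},\qquad\beta_0=\frac1{RQ}=Q^{\eps/2}Te^{-u}.
\]
Then $1\le R\le H/Q$. We keep only the arcs with $r\le R$, and in \eqref{eq:gauss} only the trivial character. By \eqref{eq:log},
\begin{equation}\label{eq:keep}
\int_\Mf|S(\alpha)|^2d\alpha\ge(\log R)\int_{-\beta_0}^{\beta_0}|S(\beta)|^2d\beta.
\end{equation}

We compare $S(\beta)$ with $\widehat f(\beta)=\int f(t)e(\beta t)\,dt$, whose norm is $\|g\|$. On the support of $f$ we have $t=e^uQ^{o(1)}$ and $f^{(j)}(t)\ll T^{j+1}t^{-j-1/2}$. Integration by parts gives
\[
\widehat f(\beta)\ll Q^{O(1)}\big(Q^{-\eps/3}\beta_0/|\beta|\big)^j
\]
for every fixed $j$, with an exponent $O(1)$ independent of $j$. So the range $|\beta|>\beta_0$ is negligible in $\int_\R S\overline{\widehat f}$. From $|S|^2\ge2\Re S\overline{\widehat f}-|\widehat f|^2$ and Fourier inversion we get
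\[
\int_{-\beta_0}^{\beta_0}|S(\beta)|^2d\beta\ge2\sum_p\frac{\log p}pg(\log p-u)^2-\|g\|^2-O(Q^{-1}).
\]
We multiply by $\log R=u-L-\frac\eps2\log Q$ and integrate over $J$. By Mertens' formula $\sum_{p\le x}p^{-1}\log p=\log x+O(1)$, the sum over $p$ may then be replaced by $\|g\|^2$ with an error $o(TL^2)$. Therefore \eqref{eq:minus} is at most
\[
\|g\|^2\int_J\Big(L+\frac\eps2\log Q\Big)du+o(TL^2).
\]
We combine this with Lemma \ref{lem:short}, approximate $w$ by step functions in \eqref{eq:second}, and let $\eps\to0$. We have proved

\begin{proposition}\label{prop:upper}
Let $\Phi$ be admissible, and let $w\ge0$ be fixed, continuous and even, with compact support in $(-\lambda,\lambda)$. Then
\[
\E I\le\Big(w(0)+\int w(\alpha)\min(|\alpha|,1)\,d\alpha\Big)L\|g\|^2+o(TL).
\]
\end{proposition}

\begin{remarks*}
Mertens' estimates are the only facts about primes that we have used. If some $L$-functions of small conductor had zeros far from the critical line, their characters would add to the terms discarded in \eqref{eq:keep}. The inequality would still hold.
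\end{remarks*}

\section{Removing the Distant Zeros}

It remains to find an admissible $\Phi$ which satisfies \eqref{eq:tail} for almost all characters. We write $\gamma=x+iy$.

\begin{definition}
A character $\chi\in\Fc$ is \emph{regular} if $Q^{|y|}\le((2+|x|)\log Q)^8$ for every zero of $L(s,\chi)$.
\end{definition}

Let $N(\sigma,V,\chi)$ count the zeros with $\Re\rho\ge\sigma$ and $|\Im\rho|\le V$. Montgomery's density theorem \cite[Theorem 12.2]{M1} implies
\[
\sum_{q\le Q}\ \sumstar_{\chi\bmod q}N(\sigma,V,\chi)\ll(Q^2V)^{3/2-\sigma}(\log QV)^{14}
\qquad(\tfrac12\le\sigma\le1,\ V\ge2).
\]
Apply this to the zeros with $V\le2+|x|<2V$, for $V=2,4,8,\dots$. The number of irregular characters is then
\begin{equation}\label{eq:irregular}
\ll\sum_VQ^2V(V\log Q)^{-16}(\log QV)^{14}\ll Q^2(\log Q)^{-2}.
\end{equation}

Fix $0<\eta<1/10$ and put
\[
C=24(\theta+2),\qquad k=\lceil(C+2)\log W\rceil,\qquad\delta=\eta T,\qquad T_\pm=T\pm3\delta.
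\]
Define
\[
\Phi_\pm(z)=c\int_{-T_\pm}^{T_\pm}\Big(\frac{\sin((z-t)/\delta)}{(z-t)/\delta}\Big)^{2k}dt,
\]
where $c$ normalizes the integral over all of $\R$ to be $1$. Thus $c\delta\ll\sqrt k$. These functions have exponential type $\Omega=2k/\delta$ and take values in $[0,1]$ on $\R$. We have $\Phi_+(x)=1-o(1)$ for $|x|\le T$, and
\begin{equation}\label{eq:decay}
\Phi_\pm(x+iy)\ll e^{\Omega|y|}\Big(\frac{|x|-T_\pm}\delta\Big)^{1-2k}\qquad\text{if }|x|\ge T_\pm+3\delta.
\end{equation}
Hence $\Phi_\pm$ are admissible, and their Fourier transforms satisfy
\begin{equation}\label{eq:gpm}
g_\pm(0)=T_\pm/\pi,\qquad\|g_\pm\|^2\le T_\pm/\pi.
\end{equation}

Let $\chi$ be regular. Consider the zeros with $3^j\le(|x|-T_\pm)/\delta<3^{j+1}$, where $j\ge1$. There are $O((3^jW)^2)$ of them, and each satisfies $e^{(2L+\Omega)|y|}\le e^{3L|y|}\ll(3^jW)^C$. By \eqref{eq:decay},
\begin{equation}\label{eq:far}
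\sum_{|x|\ge T_\pm+3\delta}|\Phi_\pm(\gamma)|e^{2L|y|}\ll\sum_{j\ge1}(3^jW)^{C+2}3^{j(1-2k)}\ll1.
\end{equation}
In particular $\Phi_-$ satisfies \eqref{eq:tail}.

We use $\Phi_+$ to count the zeros. There are $O(\Nc)$ zeros with $|x|\le2T$. If $\chi$ is regular, each of them has $\Omega|y|\ll(\log W)^2/(T\log Q)=o(1)$. By Bernstein's inequality,
\[
|\Phi_+(\gamma)-\Phi_+(x)|\le e^{\Omega|y|}-1=o(1).
\]
Together with \eqref{eq:far} this gives $N(T,\chi)\le\sum_\gamma\Phi_+(\gamma)+o(\Nc)$. For irregular $\chi$ we use $N(T,\chi)\ll\Nc$ and \eqref{eq:irregular}. By \eqref{eq:first} and \eqref{eq:gpm}, the mean of $N(T,\chi)$ is at most $(1+3\eta+o(1))\Nc$. Since $\eta$ is arbitrary,
\begin{equation}\label{eq:N}
\E N(T,\chi)\le(1+o(1))\Nc.
\end{equation}

\section{Conclusion}

We can now prove Theorem \ref{thm:general}. Since $\kappa(v)$ varies continuously under dilation, we may assume that $v$ has compact support in $(-\lambda/2,\lambda/2)$. For $w$ as in \eqref{eq:w} we have $\int w=1$ and $w(0)=\|v\|^2$. Hence
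\[
w(0)+\int w(\alpha)\min(|\alpha|,1)\,d\alpha=2-\kappa(v).
\]
Take $\Phi=\Phi_-$ and sum Lemma \ref{lem:count} over the regular characters. By \eqref{eq:first}, \eqref{eq:irregular} and \eqref{eq:gpm}, the terms $4Z(0)$ contribute $(4-12\eta+o(1))\Nc|\Fc|$. As $I\ge0$, Proposition \ref{prop:upper} bounds the sum of the terms $I$ by $(2-\kappa(v)+o(1))\Nc|\Fc|$. Thus both $\E(N_{00}+2N)$ and $\E(2N_d+N)$ are at least
\[
(2+\kappa(v)-12\eta-o(1))\Nc.
\]
Inserting \eqref{eq:N} and letting $\eta\to0$ proves Theorem \ref{thm:general}.

For Theorem \ref{thm:main} we have $\lambda=2$. On $[-1,1]$ choose $v=\frac12+\frac19h$ with $h(x)=1-3x^2$. Then $v>0$, $\int h=0$ and $\int h^2=8/5$. For $|x|\le1$ we find
\begin{align*}
\int_{-1}^1(1-|x-y|)^+dy&=1-\tfrac12x^2,\\
\int_{-1}^1(1-|x-y|)^+h(y)\,dy&=\tfrac12-2x^2+|x|^3+\tfrac14x^4.
\end{align*}
So the bilinear form in \eqref{eq:kappa} takes the values $5/3$, $4/15$ and $19/42$ at $(1,1)$, $(1,h)$ and $(h,h)$. Therefore
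\[
\kappa(v)=1-\Big(\frac12+\frac8{405}\Big)+\Big(\frac5{12}+\frac4{135}+\frac{19}{3402}\Big)=\frac{31711}{34020}=0.93212\dots,
\]
and $(1+\kappa(v))/2=0.96606\dots$. This gives Theorem \ref{thm:main}, subject to Theorem \ref{thm:sieve}.

\section{Counting Farey Fractions}\label{sec:farey}

The next three sections prove Theorem \ref{thm:sieve}. From the preceding ones they use only \eqref{eq:gauss} and \eqref{eq:log}. Recall that $1\le H\le Q^{2-\eps}$.

Fix $0<c_1<c_2\le1$, a residue class $c$ modulo $m$, and $0<\delta<1$. Let $\Xc\subset\R/\Z$ be the set of reduced fractions $b/q$ with
\begin{equation}\label{eq:X}
c_1Q<q\le c_2Q,\qquad q\equiv c\pmod m.
\end{equation}
Let $\nu(\alpha)$ be the number of points of $\Xc$ in $[\alpha,\alpha+\delta/H]$. The points are $Q^{-2}$-spaced, so for large $Q$
\begin{equation}\label{eq:nu}
\nu(\alpha)\le2\delta Q^2/H.
\end{equation}

\begin{lemma}\label{lem:farey}
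There is a fixed $Y\ge3$ such that, for all large $Q$, we have $\nu(\alpha)=0$ on $\Mf(1/Y)$ and
\[
\Big|\nu(\alpha)-\frac{\delta|\Xc|}H\Big|\le\frac{\delta^2Q^2}H\qquad\text{if }\alpha\notin\Mf(Y).
\]
\end{lemma}

\begin{proof}
If $\alpha\in\Mf(1/3)$, then $|\alpha-a/r|\le1/(3rQ)$ for some $a$ and some $r\le H/(3Q)$. The whole interval $[\alpha,\alpha+\delta/H]$ then lies within $2/(3rQ)$ of $a/r$. Since $r<c_1Q$, every point of $\Xc$ differs from $a/r$, and hence by at least $1/(rQ)$. This proves the first assertion.

For the second, consider the lattice
\[
\Gamma=\Big\{\Big(\frac qQ,\frac{(b-\alpha q)H}Q\Big):(q,b)\in\Z^2\Big\}
\]
of covolume $\Delta=H/Q^2$. Then $\nu(\alpha)$ counts the primitive points of $\Gamma$ with $q\equiv c\pmod m$ in the fixed trapezoid $c_1<x\le c_2$, $0\le z\le\delta x$.

Let $\alpha\notin\Mf(Y)$ and $Q>Y$. By \eqref{eq:arcs}, every non-zero vector of $\Gamma$ has length greater than $Y\Delta$. Take a reduced basis $\omega_1,\omega_2$, so that
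\[
|\omega_1|\le|\omega_2|,\qquad|\omega_1||\omega_2|\asymp\Delta,\qquad|n_1\omega_1+n_2\omega_2|\asymp|n_1||\omega_1|+|n_2||\omega_2|.
\]
Then $|\omega_1|>Y\Delta$ and $|\omega_2|\ll1/Y$.

Let $K$ be a large integer. We first count the points with $q\equiv c\pmod m$ such that $\gcd(q,b)$ has no prime factor $p\le K$. They form a union of cosets of $mK!\,\Gamma$, whose number does not depend on $\alpha$. This sublattice has a fundamental cell of diameter $O_K(1/Y)$. So the trapezoid contains $(d_K+O_K(1/Y))\Delta^{-1}$ such points, where $d_K\ll1$ does not depend on $\alpha$.

A point just counted which is not primitive belongs to $d\,\Gamma$ for some $d>K$. On the line $\R\omega_1$ the trapezoid contains only $O(1/|\omega_1|)=O(1/(Y\Delta))$ lattice points in all. Off this line, $d\,\Gamma$ meets the trapezoid only if $d|\omega_2|\ll1$, and then in $O(1/(d^2\Delta))$ points. Summing over $d>K$ we obtain
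\[
\nu(\alpha)=\big(d_K+O(1/K)+O_K(1/Y)\big)\Delta^{-1}\qquad(\alpha\notin\Mf(Y)).
\]
The set $\Mf(Y)$ has measure at most $2Y^2\Delta=o(1)$, and $\int_0^1\nu=\delta|\Xc|/H$. By \eqref{eq:nu}, the same formula therefore holds for $\delta|\Xc|/H$, with an extra error $o(\Delta^{-1})$. We subtract the two formulas and choose first $K$ and then $Y$ large.
\end{proof}

\section{The Edges of the Major Arcs}

On $\Mf(Y)\setminus\Mf(1/Y)$ the density of $\Xc$ fluctuates, and a general exponential sum could concentrate there. The absence of small prime factors prevents this.

\begin{lemma}\label{lem:edge}
Let $(a_n)$ be as in Theorem \ref{thm:sieve}. For fixed $Y\ge3$ we have
\[
\int_{\Mf(Y)\setminus\Mf(1/Y)}|S(\alpha)|^2d\alpha\ll\frac{\log\log Q}{\log Q}\|a\|^2.
\]
\end{lemma}

\begin{proof}
Put $\sigma(\beta)=Q\max(1/H,|\beta|)$. Every $\alpha$ in the domain of integration has the form $b/q+\beta$ with $(b,q)=1$ and $1/Y<q\sigma(\beta)\le Y$. So the integral is at most
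\begin{equation}\label{eq:edge}
\int_\R\ \sum_{1/Y<q\sigma(\beta)\le Y}A_\beta(q)\,d\beta.
\end{equation}
Fix $\beta$, and put $R=Y/\sigma(\beta)$ and $U=Q^{\eps/3}$. Then $RU\le Q$ for large $Q$, so \eqref{eq:gauss} applies to all $q\le RU$. The sum of $1/\varphi(k)$ over $x/Y^2<k\le x$ is bounded uniformly in $x$. Hence
\[
\sum_{R/Y^2<q\le R}A_\beta(q)\ll(\log\log Q)\sum_{r\le R}B_\beta(r).
\]
On the other hand, \eqref{eq:gauss} and \eqref{eq:log} give
\[
(\log U)\sum_{r\le R}B_\beta(r)\le\sum_{q\le RU}A_\beta(q).
\]
Therefore \eqref{eq:edge} is
\[
\ll\frac{\log\log Q}{\log Q}\sum_{q\le YUH/Q}\ \sumstar_{b\bmod q}\int_{|\beta|\le YU/(qQ)}\Big|S\Big(\frac bq+\beta\Big)\Big|^2d\beta.
\]
These arcs are disjoint because $2Y^2U^2H<Q^2$. Parseval's identity completes the proof.
\end{proof}

Now put $F=|S|^2$. Translating the support of $(a_n)$ does not change $F$, so $\int_0^1|F'|\ll H\|a\|^2$. As in Gallagher's proof of the large sieve, we have
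\[
F(x)=\frac H\delta\int_{x-\delta/H}^xF(\alpha)\,d\alpha+O\Big(\int_{x-\delta/H}^x|F'(\alpha)|\,d\alpha\Big).
\]
Summing over $x\in\Xc$ and using \eqref{eq:nu} gives
\[
\sum_{x\in\Xc}F(x)=\frac H\delta\int_0^1\nu(\alpha)F(\alpha)\,d\alpha+O(\delta Q^2\|a\|^2),
\]
with an absolute implied constant. By Lemma \ref{lem:farey}, the weight $H\nu/\delta$ vanishes on $\Mf(1/Y)$ and is within $\delta Q^2$ of $|\Xc|$ outside $\Mf(Y)$. In between it is at most $2Q^2$, and Lemma \ref{lem:edge} applies. Letting $\delta\to0$ we obtain

\begin{proposition}\label{prop:additive}
Let $(a_n)$ be as in Theorem \ref{thm:sieve}. If $q$ runs over the integers \eqref{eq:X}, then
\[
\sum_qA_0(q)=\Big(\sum_q\varphi(q)\Big)\int_\mf|S(\alpha)|^2d\alpha+o(Q^2\|a\|^2).
\]
\end{proposition}

\section{From Fractions to Characters}\label{sec:proofsieve}

The identity \eqref{eq:gauss} can be inverted. For $n\le Q$ we have
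\[
B_0(n)=\sum_{\substack{qk=n\\(q,k)=1}}\frac{\mu(k)}k\frac{\varphi(q)}qA_0(q).
\]
Indeed, insert \eqref{eq:gauss} on the right. The coefficient of $B_0(n/\ell)$ vanishes unless $\ell$ is squarefree and coprime to $n/\ell$, and in that case it equals $\ell^{-1}\sum_{k\mid\ell}\mu(k)$. Summing over $n$ we get
\begin{equation}\label{eq:invert}
\sum_{n\le Q}B_0(n)=\sum_{q\le Q}c(q)A_0(q),\qquad
c(q)=\frac{\varphi(q)}q\sum_{\substack{k\le Q/q\\(k,q)=1}}\frac{\mu(k)}k.
\end{equation}

Fix an integer $K\ge2$. Define $c_K(q)=0$ for $q\le Q/K$. For larger $q$, define $c_K(q)$ like $c(q)$, but with $\varphi(q)/q$ replaced by the product of $1-1/p$ over the primes $p\mid q$ with $p\le K$. Then
\[
|c(q)-c_K(q)|\le\sum_{k\le Q/q}\frac1k\Big(\mathbf 1_{q\le Q/K}+\sum_{p\mid q,\ p>K}\frac1p\Big).
\]
The reduced fractions with denominators $q\le x$ divisible by $d$ are $d/x^2$-spaced. So the additive large sieve \cite[Theorem 7.7]{IK} gives
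\[
\sum_{q\le x,\ d\mid q}A_0(q)\ll(x^2/d+H)\|a\|^2.
\]
We use this with $d=1$, $x=Q/\max(k,K)$ and with $d=p$, $x=Q/k$. The result is
\begin{equation}\label{eq:approx}
\sum_{q\le Q}|c(q)-c_K(q)|A_0(q)\ll\Big(\frac{Q^2}K+H\log^2Q\Big)\|a\|^2,
\end{equation}
with an absolute implied constant.

On each interval $Q/(j+1)<q\le Q/j$ with $1\le j<K$, the weight $c_K(q)$ depends only on $q$ modulo $K!$. Hence Proposition \ref{prop:additive} yields
\[
\sum_qc_K(q)A_0(q)=\Big(\sum_qc_K(q)\varphi(q)\Big)\int_\mf|S(\alpha)|^2d\alpha+o(Q^2\|a\|^2).
\]
To identify the constant, apply \eqref{eq:invert} and \eqref{eq:approx} to the sequence with $a_1=1$ and all other terms zero. Then $A_0(q)=\varphi(q)$, and $B_0(n)$ is the number of primitive characters modulo $n$. So
\[
\sum_qc_K(q)\varphi(q)=|\Fc|+O(Q^2/K+\log^2Q).
\]
Finally, the trivial character contributes $B_0(1)\ll H\|a\|^2$ to \eqref{eq:invert}, which is negligible. Dividing by $|\Fc|$ and letting $K\to\infty$ gives \eqref{eq:sieve}. This completes the proofs of Theorems \ref{thm:sieve}, \ref{thm:general} and \ref{thm:main}.

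\section{Computing the Form Factor}

We finish with Theorem \ref{thm:pair}. Take $T=1$, so that $L=\log Q$, $\lambda=2$ and $\Phi$ is admissible. Since $Z(-u)=\overline{Z(u)}$, the left side of the theorem equals $\E I$. By Lemmas \ref{lem:partition} and \ref{lem:short}, by \eqref{eq:minus}, and by the lower bound in Section \ref{sec:major}, it suffices to prove
\begin{equation}\label{eq:goal}
\int_\Mf|S(\alpha)|^2d\alpha\le(u-L)\|g\|^2+o(L)
\end{equation}
uniformly for $1+\eps\le u/L\le\frac{12}7-\eps$.

Put $x=e^u$ and $R=H/Q\asymp x/Q$. For a primitive character $\psi$ modulo $r\le R$ let
\[
S^\flat(\beta,\psi)=\sum_p\psi(p)(\log p)f(p)e(p\beta)-\mathbf 1_{r=1}\widehat f(\beta).
\]
We expand the left side of \eqref{eq:goal} by \eqref{eq:gauss}. The term $\widehat f$ alone contributes at most
\[
\|g\|^2\sum_{k\le R}\frac{\mu^2(k)}{\varphi(k)}=(u-L+O(1))\|g\|^2.
\]
Each $\psi$ occurs with total weight $O(L^2)$. By Cauchy's inequality, \eqref{eq:goal} will follow if we show that
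\begin{equation}\label{eq:flat}
\sum_{r\le R}\ \sumstar_{\psi\bmod r}\int_{|\beta|\le1/(rQ)}|S^\flat(\beta,\psi)|^2d\beta\ll Q^{-c}
\end{equation}
for some $c>0$.

Fix a small $\eta>0$ and put $V=Q^\eta R/r$. For $|\beta|\le1/(rQ)$ the explicit formula gives
\[
S^\flat(\beta,\psi)=-\int f(t)e(\beta t)\sum_{|\Im\rho|\le V}t^{\rho-1}dt+O(1),
\]
where $\rho$ runs over the non-trivial zeros of $L(s,\psi)$. The error term covers the higher prime powers, the trivial zeros and the zeros with $|\Im\rho|>V$. The last are negligible by repeated partial integration, since $\beta t\ll R/r$. The error term contributes $O(R/Q)=O(Q^{-2/7})$ to \eqref{eq:flat}.

For the sum over zeros we extend the integration in $\beta$ to $\R$ and apply Plancherel's theorem. With both zeros restricted to height at most $V$, we get
\begin{align*}
\int g(y-u)^2\Big|\sum_\rho e^{(\rho-1)y}\Big|^2dy
&\ll\sum_\rho\sum_{\rho'}\frac{x^{\Re\rho+\Re\rho'-2}}{1+|\Im\rho-\Im\rho'|^2}\\
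&\ll L\sum_\rho x^{2\Re\rho-2}.
\end{align*}
Huxley's density theorem \cite{Hu} states that
\[
\sum_{r\le R_1}\ \sumstar_{\psi\bmod r}N(\sigma,V_1,\psi)\ll(R_1^2V_1)^{\frac{12}5(1-\sigma)+\eta}
\qquad(\tfrac12\le\sigma\le1,\ V_1\ge2).
\]
We apply it to dyadic ranges of $r$, in which $r^2V\le Q^\eta R^2$. By \eqref{eq:quasi} only $\sigma\le7/8$ occurs. So the zeros contribute to \eqref{eq:flat} at most
\[
Q^{O(\eta)}\max_{1/2\le\sigma\le7/8}\big(R^{12/5}/x\big)^{2(1-\sigma)}.
\]
Since $R^{12/5}/x\ll x^{7/5}Q^{-12/5}\le Q^{-7\eps/5}$, this is $O(Q^{-\eps/4})$ for $\eta$ small enough. This proves \eqref{eq:flat}, and with it Theorem \ref{thm:pair}.

\end{document}
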